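\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,a4wide,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Regularity of the free boundary]{Regularity and singularities of the free boundary for fully nonlinear degenerate parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

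\begin{document}
\begin{abstract}
Nonnegative solutions of $u_t=|Du|^\gamma F(D^2u)$, $\gamma>0$, and of the degenerate parabolic $p$-Laplace equation propagate with finite speed. We describe their free boundary outside the initial support, at all times and for arbitrary continuous, compactly supported data. Every free boundary point is regular, or is a head-on collision of two planar fronts, or is a focusing point at which the pressure grows superlinearly. The regular points form a $C^{1,\alpha}$ hypersurface, which is $C^\infty$ for the $p$-Laplacian. The other points form a closed set of Hausdorff dimension at most $n-\e$ in the $n$-dimensional free boundary. The main tool is a boundary Harnack inequality at the critical set of $u$, which requires no information on the geometry of that set.
\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge2$ and $\gamma>0$. This paper concerns nonnegative viscosity solutions of
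\begin{equation}\label{eq:main}
u_t=|Du|^\gamma F(Du,D^2u),
\end{equation}
where $F$ is of one of the following two types.
\begin{enumerate}[label=(\Alph*)]
\item\label{A} $F=F(M)$ is uniformly elliptic, convex or concave, and positively homogeneous of degree one. Pucci's operators are included.
\item\label{B} $F(\xi,M)=\tr M+(p-2)|\xi|^{-2}M\xi\cdot\xi$ with $1<p<\infty$.
\end{enumerate}
For $\gamma=p-2$, case \ref{B} is the equation $u_t=\Delta_pu$. The diffusion in \eqref{eq:main} vanishes with the gradient. As a result, the bounded solution in $\R^n\times(0,\infty)$ with
\begin{equation}\label{eq:data}
u(\cdot,0)=u_0\in C_c(\R^n),\qquad u_0\ge0,\quad u_0\not\equiv0,
\end{equation}
has compact support at every time, and it creates its own boundary $\partial\{u>0\}$.

H\"older gradient estimates for \eqref{eq:main} are known in the interior \cite{IJS19,LLY24} and, for type \ref{A}, at a prescribed boundary \cite{Yun25}. Our aim is a regularity theory at the free boundary. There are two obstacles. First, singularities do occur, since fronts collide and holes close, and we have no monotonicity formula with which to classify them. Second, the linearized equation degenerates on the set $\{Du=0\}$. This set contains the free boundary, and also interior critical points about which nothing is known in advance.

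\subsection{Main results}
Put $\beta=1/\gamma$ and define the \emph{pressure} $v\ge0$ by $u=v^{1+\beta}/(1+\beta)$. For $\zeta\in\R^n\setminus\{0\}$ let
\begin{equation*}
H(\zeta)=\beta|\zeta|^\gamma F(\zeta,\zeta\otimes\zeta)>0,\qquad \ell_\zeta(x,t)=\zeta\cdot x+H(\zeta)t .
\end{equation*}
Then $(\ell_\zeta)_+$ is the pressure of a solution $W_\zeta$, called a \emph{planar wave}. We say that $u$ is \emph{$\e$-flat} in a set, with respect to an affine function $\ell$, if
\begin{equation*}
(\ell-\e)_+\le v\le(\ell+\e)_+\quad\text{in that set.}
\end{equation*}
A free boundary point is \emph{regular} if the following holds in a space-time neighborhood of it: $\{u>0\}=\{t>T(x)\}$ with $T\in C^{1,\alpha}$, the pressure is $C^{1,\alpha}$ in $(x,t)$ on $\overline{\{u>0\}}$, and $Dv\ne0$ and $v_t=H(Dv)$ on the free boundary. In particular $DT\neq0$ there, so the time slices of the free boundary are $C^{1,\alpha}$ hypersurfaces as well. The exponent $\alpha>0$ is universal, that is, it depends only on $n$, $\gamma$ and the ellipticity constants.

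We begin with the model situation of a nearly planar front.

\begin{theorem}[Flat free boundaries]\label{thm:flat}
There is a universal $\bar\e>0$ with the following property. Let $u\ge0$ solve \eqref{eq:main} in $B_1\times(-1,0]$, and let it be $\bar\e$-flat there with respect to $\ell_\zeta$, $|\zeta|=1$. Then every free boundary point in $B_{1/2}\times(-1/2,0)$ is regular. In case \ref{B}, the free boundary is $C^\infty$ near every regular point.
\end{theorem}

Now let $u$ solve \eqref{eq:main}--\eqref{eq:data}. Define the \emph{arrival time} $T$, and the part $\Gamma$ of the free boundary that lies outside the initial support, by
\begin{equation*}
T(x)=\inf\{t>0:u(x,t)>0\},\qquad \Omega_0=\R^n\setminus\supp u_0,\qquad \Gamma=\{(x,T(x)):x\in\Omega_0\}.
\end{equation*}
A first step in our analysis shows that $T$ is locally Lipschitz in $\Omega_0$, so that $\Gamma$ is an $n$-dimensional graph. The next two theorems are the main results.

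\begin{theorem}[Classification of free boundary points]\label{thm:class}
Let $u$ solve \eqref{eq:main}--\eqref{eq:data}, let $(x_0,t_0)\in\Gamma$, and set $v_r(x,t)=v(x_0+rx,t_0+rt)/r$. Exactly one of the following holds as $r\to0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(Regular point)} The point $(x_0,t_0)$ is regular, and $v_r\to(\ell_\zeta)_+$ for some $\zeta\ne0$.
\item \textup{(Collision)} There are $\zeta\neq0$ and $\theta>0$ such that
\begin{equation*}
v_r\to(\ell_\zeta)_++(\ell_{-\theta\zeta})_+\quad\text{locally uniformly in }\R^n\times(-\infty,0].
\end{equation*}
\item \textup{(Focusing)} $\sup_{B_1}v_r(\cdot,0)\to\infty$.
\end{enumerate}
Moreover, $(x_0,t_0)$ is regular if and only if
\begin{equation}\label{eq:criterion}
\limsup_{x\to x_0}\frac{T(x)-T(x_0)}{|x-x_0|}>0 .
\end{equation}
\end{theorem}

By \eqref{eq:criterion}, a point is regular as soon as the front leaves it with finite speed along one sequence of points. In particular, a corner or a conical tip cannot travel with finite speed.

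\begin{theorem}[Partial regularity]\label{thm:partial}
Let $u$ solve \eqref{eq:main}--\eqref{eq:data}, and let $\Sigma$ be the set of points of $\Gamma$ that are not regular. Then $\Sigma$ is closed in $\Gamma$, and there is a universal $\e\in(0,1)$ such that
\begin{equation*}
\dim_{\mathcal H}\Sigma\le n-\e,\qquad\text{and}\qquad \dim_{\mathcal H}\{x:(x,t)\in\Sigma\}\le n-1-\e\quad\text{for a.e. }t>0.
\end{equation*}
\end{theorem}

\begin{corollary}[Regularity after an explicit time]\label{cor:eventual}
Let $u$ solve \eqref{eq:main}--\eqref{eq:data}. Suppose that $F$ is invariant under orthogonal changes of variables and that $\supp u_0\subset\overline{B}_R$. Then every free boundary point with $t>\sup_{\overline B_R}T$ is regular. For $u_t=\Delta_pu$, $p>2$, the free boundary is therefore $C^\infty$ once $u$ is positive on $\overline B_R$.
\end{corollary}

No nondegeneracy, smoothness or geometric condition is imposed on $u_0$. The singular set cannot be removed. For rotationally invariant $F$ and radial data supported in an annulus, symmetry forces the center to be a focusing point. For suitable data supported in two concentric annuli, $T$ has a local maximum on a sphere, so $\dim_{\mathcal H}\Sigma\ge n-1$. We do not determine the best $\e$. We also make no claim about the free boundary over $\supp u_0$, where waiting times occur.

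\subsection{Related works}
Interior H\"older gradient estimates are due to Imbert--Jin--Silvestre \cite{IJS19} in case \ref{B} and to Lee--Lee--Yun \cite{LLY24} in case \ref{A}. Yun \cite{Yun25} proved the boundary estimates for the Dirichlet problem from which this paper starts. Arya--Julin \cite{AJ25} established Harnack inequalities for degenerate equations in nondivergence form, and pointed out that the evolution of the support is not completely understood.

Most of what is known on such free boundaries concerns the porous medium equation. Caffarelli--Friedman \cite{CF80} proved that the arrival time is H\"older continuous. For large times and nondegenerate data, the free boundary is Lipschitz by Caffarelli--V\'azquez--Wolanski \cite{CVW87}, $C^{1,\alpha}$ by Caffarelli--Wolanski \cite{CW90}, and smooth by Koch \cite{Koc99}. Kienzler--Koch--V\'azquez \cite{KKV18} showed that flat free boundaries are smooth, and deduced smoothness for large times without nondegeneracy. Theorem \ref{thm:flat} and Corollary \ref{cor:eventual} are counterparts of their results.

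For the $p$-Laplacian, Choe--Kim \cite{CK95} and Ko \cite{Ko00} obtained H\"older, Lipschitz and $C^{1,\alpha}$ regularity of the interface, the last two under additional assumptions. Daskalopoulos--Hamilton \cite{DH98} proved smoothness for a short time for regular nondegenerate data. Focusing solutions were constructed by Aronson--Graveleau \cite{AG93} and Gil--V\'azquez \cite{GV97}.

We are not aware of a classification of free boundary points, or of a partial regularity theorem for general data, even for $u_t=\Delta_pu$. Results of this kind are available for the Stefan problem, through the work of Caffarelli \cite{Caf77} and Figalli--Ros-Oton--Serra \cite{FRS24}. They rest on the obstacle problem, which has no analogue here.

\subsection{Strategy of the proof}
\begin{enumerate}[label=(\roman*)]
\item \textbf{Improvement of flatness.} We use the compactness scheme of De Silva \cite{DS11}; see also \cite{DFS21}. The limit equation lives in a half-space and needs no boundary condition.
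\item \textbf{A boundary Harnack inequality at the critical set.} Let $Y\ge0$ be a derivative of $u$ along a symmetry of the equation. We show that a lower bound for $Y/|Du|$ on a level set $\{|Du|=\epsilon\}$ extends to $\{0<|Du|<\epsilon\}$. The proof is a Bernstein computation with the function $g(x,t)|Du|+A|Du|^{1+\gamma}$, and it treats the free boundary and the interior critical points alike. The statement is in the spirit of \cite{DS20}, and a Bernstein argument for $u_t$ appears in \cite{LLYZ25}.
\item \textbf{The set of limiting slopes.} In place of a monotonicity formula, we use the set of values of $Du/u_t$, suitably corrected, in shrinking backward cylinders. These sets are nested. By (ii), each nonzero exposed point of their intersection produces a planar wave in every bounded blow-up. There is room for at most two such waves.
\item \textbf{Porosity.} Compactness yields a ball of regular points at about half of all dyadic scales. The dimension bound then follows as in Koskela--Rohde \cite{KR97}.
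\end{enumerate}

\subsection{Organization of the paper}
Section \ref{sec:pre} collects known estimates and two barriers. Section \ref{sec:flat} treats the model problem and proves Theorem \ref{thm:flat}. Section \ref{sec:harnack} contains the boundary Harnack inequality. Theorem \ref{thm:class} is proved in Section \ref{sec:class}, and Theorem \ref{thm:partial} and Corollary \ref{cor:eventual} in Section \ref{sec:size}.

\section{Preliminaries}\label{sec:pre}
\begin{notation}
We write $X=(x,t)$, $Q_r=B_r\times(-r,0]$ and $q=|Du|$. The symbol $D$ refers to the space variables only. The ellipticity constants of $F$ are $\lambda\le\Lambda$, the corresponding Pucci operators are $\cM^\pm$, and $\|M\|$ is the Frobenius norm. Unless stated otherwise, $c$ and $C$ are positive universal constants.
\end{notation}

\subsection{Viscosity solutions and the pressure}
Set $G(\xi,M)=|\xi|^\gamma F(\xi,M)$ and $G(0,M)=0$. This operator is continuous, so viscosity solutions are defined in the usual way. The comparison principle in bounded cylinders and stability under locally uniform limits hold \cite[Sections 6 and 8]{CIL92}. Weak solutions of $u_t=\Delta_pu$ are viscosity solutions \cite{JLM01}. Both classes of operators are invariant under rotations and compact for fixed constants. In compactness arguments we let the operator vary and pass to a convergent subsequence without further comment.

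The equation is invariant under
\begin{equation}\label{eq:scaling}
u\mapsto(\tau/r^{2+\gamma})^{\beta}\,u(x_0+rx,t_0+\tau t),\qquad r,\tau>0.
\end{equation}
In $\{u>0\}$ the pressure solves
\begin{equation}\label{eq:pressure}
v_t=\cG(Dv,vD^2v),\qquad \cG(\zeta,N)\coloneqq G(\zeta,N+\beta\zeta\otimes\zeta),
\end{equation}
and $\cG(\zeta,0)=H(\zeta)$. Homogeneity gives, for $s>0$,
\begin{equation}\label{eq:hom}
\cG(s\zeta,s^2N)=s^{2+\gamma}\cG(\zeta,N),\qquad \cG\big(\zeta,sN+(s-1)\beta\zeta\otimes\zeta\big)=s\,\cG(\zeta,N).
\end{equation}
If a smooth function $\psi$ is a subsolution or a supersolution of \eqref{eq:pressure} in $\{\psi>0\}$, then $\psi_+^{1+\beta}/(1+\beta)$ is one of \eqref{eq:main} everywhere. Indeed, its first derivatives vanish on $\{\psi\le0\}$, and $G(0,M)=0$.

\subsection{Known regularity results}
\begin{theorem}[Interior estimates \cite{IJS19,LLY24}]\label{thm:interior}
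Let $u$ solve \eqref{eq:main} in $Q_1$ with $|u|\le M$. Then $u$ and $Du$ are bounded in $C^\alpha(Q_{1/2})$ by a constant depending on $M$. If also $|Du|\ge m>0$ in $Q_{1/2}$, then $u$ is bounded in $C^{2+\alpha,1+\alpha/2}(Q_{1/4})$ by a constant depending on $M$ and $m$.
\end{theorem}

The second assertion follows from the first by the Evans--Krylov and Schauder estimates \cite{Wan92b}. Thus a bounded sequence of solutions has a subsequence that converges locally uniformly, together with the gradients, to a solution $w$. The convergence holds in $C^{2,1}_{\rm loc}(\{Dw\neq0\})$.

Let $\cY(u)$ be the linear span of $u_{x_1},\dots,u_{x_n}$, $u_t$ and $u+\gamma tu_t$, regarded as functions on $\{q>0\}$. This space is compatible with \eqref{eq:scaling}. Formally, its elements solve the linearized equation. The next lemma makes this precise when $F$ is not smooth.

\begin{lemma}[Linearization]\label{lem:lin}
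Let $u$ be a solution and let $q(P)>0$. In a backward cylinder with top center $P$ there are smooth functions $u^j\to u$ in $C^{2,1}$ and operators $L_j=\partial_t-a_j^{kl}\partial_{kl}-b_j\cdot D$ such that, with $q_j=|Du^j|$,
\begin{equation*}
\tfrac12\lambda q_j^\gamma I\le a_j\le2\Lambda q_j^\gamma I,\qquad |b_j|\le Cq_j^{\gamma-1}\|D^2u^j\|+o(1),\qquad L_ju^j_{x_k}=0 .
\end{equation*}
Moreover, $L_jY^j\to0$ uniformly for every $Y\in\cY(u)$, where $Y^j$ is the same combination formed with $u^j$.

Consequently, if $Y\in\cY(u)$ is nonnegative and $Y(P)=0$, then $Y$ vanishes along every segment in $\{q>0\}$ that starts at $P$ and on which $t$ does not increase.
\end{lemma}

\begin{proof}
In case \ref{B}, $u$ is smooth in $\{q>0\}$. Take $u^j=u$ and let $L_j$ be the linearized operator.

In case \ref{A}, let $F^\delta$ be a mollification of $F$ with its value at $0$ subtracted. Solve
\begin{equation*}
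u^\delta_t=(|Du^\delta|^2+\delta^2)^{\gamma/2}F^\delta(D^2u^\delta)
\end{equation*}
in a cylinder with boundary values $u$. By \cite[Section 4]{LLY24} (see also \cite[Section 2]{Yun25}), the solutions exist, are smooth, satisfy uniform H\"older gradient estimates, and converge to $u$. By \cite{Wan92b} they converge in $C^{2,1}$ near $P$. Let $L_\delta$ be the linearized operator, which annihilates all first derivatives of $u^\delta$. The homogeneity of $F$ gives $DF^\delta(M):M=F^\delta(M)+O(\delta)$. Hence $L_\delta u^\delta=-\gamma u^\delta_t+o(1)$, while $L_\delta(tu^\delta_t)=u_t^\delta$.

Letting $j\to\infty$, we see that locally $Y$ is a viscosity supersolution of a uniformly parabolic Pucci equation with bounded drift. The last assertion is the strong maximum principle, a consequence of the weak Harnack inequality \cite{Wan92a}.
\end{proof}

\subsection{Finite speed of propagation}
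The next two lemmas are of the type introduced in \cite{CF80}.

\begin{lemma}\label{lem:wait}
There is a universal $c_0>0$ such that the following holds. Let $u\ge0$ be a solution in $B_r\times[t_1,t_1+\tau]$ with $u(\cdot,t_1)=0$ and $u\le c_0(r^{2+\gamma}/\tau)^\beta$. Then $u=0$ in $B_{r/2}\times[t_1,t_1+\tau]$.
\end{lemma}

\begin{proof}
Take $r=\tau=1$ and $t_1=0$. For $y\in B_{1/2}$ let $w=ce^t|x-y|^{1+2\beta}$. For $x\neq y$ we have $G(Dw,D^2w)\le Cc^\gamma w\le w_t$ if $c$ is small. At $x=y$ the first derivatives of $w$ vanish. So $w$ is a supersolution, and $u\le w$ if $c_0$ is small.
\end{proof}

\begin{lemma}\label{lem:expand}
There is a universal $C_0$ such that the following holds. Let $u\ge0$ be a solution in $B_{6r}\times(a,t_0+\tau]$ with $t_0-a\ge2\tau$, and suppose that $(t-a)^\beta u$ is nondecreasing in $t$. If $\sup_{B_r}u(\cdot,t_0)\ge C_0(r^{2+\gamma}/\tau)^\beta$, then $u(\cdot,t_0+\tau)>0$ in $B_r$.
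\end{lemma}

\begin{proof}
Take $r=\tau=1$ and $t_0=0$. Let $\Phi(y)=s_+^{1+\beta}$ with $s=1-|y|^2$. For $s>0$,
\begin{equation*}
|D\Phi|^\gamma\cM^-(D^2\Phi)=c|y|^\gamma s^\beta\cM^-(4\beta y\otimes y-2sI).
\end{equation*}
This is bounded, and it is at least $cs^\beta$ for small $s$. Choosing first $\delta$ small and then $k$ large, we obtain $\delta(|y||D\Phi|-k\Phi)\le|D\Phi|^\gamma\cM^-(D^2\Phi)$. Therefore, for every $m>0$,
\begin{equation}\label{eq:barenblatt}
mR(t)^{-k}\,\Phi\Big(\frac{x-\bar x}{R(t)}\Big),\qquad R'=\delta m^\gamma R^{-1-\gamma-k\gamma},
\end{equation}
is a subsolution. The radius $R(t)$ tends to infinity, and it reaches $3$ within time $Cm^{-\gamma}$.

Let $\bar x$ maximize $(2-|x|)^ku(x,0)$ in $\overline B_2$. Put $d=2-|\bar x|$ and $h=u(\bar x,0)\ge C_0d^{-k}$. By monotonicity, $u\le Ch$ in $B_{d/2}(\bar x)\times[-1,0]$. Theorem \ref{thm:interior} and \eqref{eq:scaling} give $u(\cdot,0)\ge h/2$ in $B_{cd}(\bar x)$. Compare $u$ with \eqref{eq:barenblatt} for $R(0)=cd$ and $m=(cd)^kh/2\ge c^kC_0/2$. If $C_0$ is large, then $u>0$ in $B_3(\bar x)\supset B_1$ at some time $t\le1$. By monotonicity the same is true at $t=1$.
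\end{proof}

\begin{definition}
Let $B$ be a ball. A solution $u\ge0$ in $B\times(a,b)$ is \emph{admissible} if it vanishes for all $t$ close to $a$, and $(t-a)^\beta u$ is nondecreasing in $t$. We then write $\{u>0\}=\{t>T(x)\}$, with $T(x)=b$ if $u(x,\cdot)\equiv0$.
\end{definition}

Let $u$ solve \eqref{eq:main}--\eqref{eq:data}. By Lemma \ref{lem:wait}, $u$ has compact support in bounded time intervals, and $T$ is locally bounded away from zero in $\Omega_0$. By \eqref{eq:barenblatt}, $T$ is locally bounded above. For $s\ge1$, the comparison principle gives $s^\beta u(x,st)\ge u(x,t)$. Thus $t^\beta u$ is nondecreasing, which is the B\'enilan--Crandall inequality \cite{BC81}. Hence $u$ is admissible in $B\times(0,\infty)$ for every ball $B\Subset\Omega_0$.

\section{The model problem: flat free boundaries}\label{sec:flat}
\subsection{The linearized problem}
In this subsection the space variables are $(x',z)\in\R^{n-1}\times\R$, the index $n$ refers to $z$, and
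\begin{equation*}
R_r=\{|x'|<r,\ 0<z<r,\ -r<t\le0\}.
\end{equation*}
We consider operators $\cL w=w_t-za^{ij}w_{ij}-b\cdot Dw$ with
\begin{equation}\label{eq:coeff}
\mu I\le a\le\mu^{-1}I,\qquad|b|\le\mu^{-1},\qquad b^n\ge(1+\beta/2)a^{nn},
\end{equation}
and constants may depend on $\mu$. Functions are $C^{2,1}$ for $z>0$, and nothing is imposed at $z=0$. This class is invariant under dilations of $(x',z,t)$. Fix $B\ge1$ so large that
\begin{equation*}
\varphi=|x'|^2-t-Bz\quad\text{satisfies}\quad\cL\varphi\ge2\quad\text{in }R_1.
\end{equation*}

\begin{lemma}\label{lem:mp}
Let $w$ be bounded in $R_1$ and continuous on $\overline R_1\cap\{z>0\}$. Suppose that $\cL w\le A$ with $A>0$, and let $0<h\le1$. Then the supremum of $w-A\varphi$ over $R_1\cap\{z<h\}$ is at most its supremum over the faces $\{z=h\}$, $\{|x'|=1\}$ and $\{t=-1\}$ of this set.
\end{lemma}

\begin{proof}
By \eqref{eq:coeff}, $\cL z^{-\beta/2}\ge0$. Hence $w-A\varphi-\delta z^{-\beta/2}$ is a strict subsolution that tends to $-\infty$ as $z\to0$. Apply the maximum principle and let $\delta\to0$.
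\end{proof}

\begin{lemma}\label{lem:holder}
If $\cL w=0$ and $|w|\le1$ in $R_1$, then $\|w\|_{C^\alpha(R_{1/2})}\le C$ for some $\alpha>0$.
\end{lemma}

\begin{proof}
Suppose that $0\le w\le1$ in $R_2$. Replacing $w$ by $1-w$ if necessary, we may assume $w\ge1/2$ at the point $x'=0$, $z=1/2$, $t=-3/2$. Let $h=1/(4B)$. The Krylov--Safonov Harnack inequality gives $w\ge c$ on $\overline R_1\cap\{z=h\}$. On the three faces in Lemma \ref{lem:mp} we have $-w-c\varphi\le-c(1-Bh)$. Hence $w\ge c(1-Bh-|x'|^2-|t|)\ge c/4$ in $R_h$.

By scaling, the oscillation of $w$ decays like a power at each point of $\{z=0\}$. The lemma follows by combining this with the interior H\"older estimate in cylinders of size comparable to $z$.
\end{proof}

\begin{lemma}\label{lem:c1a}
Let $\cF(\eta,N)$ be Lipschitz, with $\cF(0,0)=0$, and let it be uniformly elliptic and convex or concave in $N$. Suppose that, for some $H>0$ and all $s,s'\in\R$,
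\begin{equation}\label{eq:structure}
\cF(\eta+se_n,N+s'e_n\otimes e_n)=\cF(\eta,N)+(1+\gamma)Hs+\gamma Hs'.
\end{equation}
Let $|\phi|\le1$ be a viscosity solution of $\phi_t=\cF(D\phi,zD^2\phi)$ in $R_1$. Then there is an affine function $l(x',z,t)$, with coefficients bounded by $C$, such that $l_t=\cF(Dl,0)$ and
\begin{equation*}
|\phi-l|\le Cr^{1+\alpha}\quad\text{in }R_r\quad\text{for all }r\le1/4 .
\end{equation*}
The constants depend only on $n$, $\gamma$, and the Lipschitz and ellipticity constants of $\cF$.
\end{lemma}

\begin{proof}
By \cite{Wan92b}, $\phi$ is a classical solution for $z>0$. The difference $w$ of two solutions satisfies an equation $\cL w=0$. By \eqref{eq:structure} we may take $a^{nn}=\gamma H$ and $b^n=(1+\gamma)H$, so \eqref{eq:coeff} holds.

Constants are solutions, and the equation is invariant under translations in $x'$ and $t$. We may therefore apply Lemma \ref{lem:holder} repeatedly to incremental quotients in these variables, as in \cite[Section 5.3]{CC95}. This bounds $\phi$, $D_{x'}\phi$ and $\phi_t$ in $C^\alpha(R_{1/2})$. Choose $l$ with the same value and the same derivatives in $x'$ and $t$ as $\phi$ at the origin. By \eqref{eq:structure}, there is a unique $l_z$ for which $l_t=\cF(Dl,0)$. Then $w=\phi-l$ solves an equation $\cL w=0$, and
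\begin{equation*}
|w(x',z,t)-w(0,z,0)|\le\delta\coloneqq Cr^{1+\alpha}\quad\text{in }R_r .
\end{equation*}

Dilate $R_r$ to $R_1$ and let $S=\sup_{R_1}(w-2\delta\varphi)$. On $\{|x'|=1\}\cup\{t=-1\}$,
\begin{equation*}
w-2\delta\varphi\le w(0,z,0)+2\delta Bz-\delta\le S-\delta .
\end{equation*}
By Lemma \ref{lem:mp}, the value $S$ is attained on $\{z=1\}$. It follows that $w\le w(0,1,0)+C\delta$ in $R_1$. The same argument applies to $-w$. Since $w$ vanishes at the origin, $|w|\le C\delta$.
\end{proof}

\subsection{Improvement of flatness}
We shall use the following consequence of Theorem \ref{thm:interior} and interpolation. Let $|\zeta|$ be comparable to $1$. Suppose that $|v-\ell_\zeta-c|\le\delta$ in a backward cylinder of unit size on which $\ell_\zeta+c$ is comparable to $1$. If $\delta$ is small, then $Dv$ stays away from zero in a smaller cylinder, and there
\begin{equation}\label{eq:interp}
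\|v-\ell_\zeta-c\|_{C^{2+\vartheta,1+\vartheta/2}}\le C\delta^\vartheta\quad\text{for a universal }\vartheta>0 .
\end{equation}

\begin{lemma}\label{lem:improve}
There are universal $\rho,\e_1,\alpha\in(0,1)$ with the following property. Let $u$ be $\e$-flat in $Q_1$ with respect to $\ell_\zeta$, where $\e\le\e_1$ and $1/2\le|\zeta|\le2$. Suppose that $u(0,0)=0$ and that the origin is a limit of points of $\{u>0\}\cap Q_1$. Then $u$ is $\rho^{1+\alpha}\e$-flat in $Q_\rho$ with respect to some $\ell_{\zeta'}$ with $|\zeta'-\zeta|\le C\e$.
\end{lemma}

\begin{proof}
By a rotation and \eqref{eq:scaling} we may assume $\zeta=e_n$. Put $H=H(e_n)$ and use the coordinates $x'$, $z=x_n+Ht$ and $t$. At the cost of universal factors, we may assume that flatness holds in the box $\{|x'|<1,\ |z|<1,\ -1<t\le0\}$.

Let $\alpha$ be as in Lemma \ref{lem:c1a}, and fix $r\le1/4$. We claim that for small $\e$, depending on $r$, the solution is $C\e r^{1+\alpha}$-flat in the box of size $r/2$ with respect to some $\ell_{\zeta'}+c'$ with $|\zeta'-e_n|\le C\e$. The assumption at the origin then gives $|c'|\le C\e r^{1+\alpha}$. The lemma follows, with $\alpha/2$ in place of $\alpha$, by fixing $r$ small. To prove the claim, it suffices to verify it along a subsequence of any sequence of solutions with $\e=\e_j\to0$. We omit the index on $\cG$ and $H$.

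\emph{Step 1: the interior.} Write $v_j=z+\e_j\phi_j$. Then $|\phi_j|\le1$ for $z\ge\e_j$, and
\begin{equation*}
\partial_t\phi_j=\cF_j(D\phi_j,v_jD^2\phi_j),\qquad\cF_j(\eta,N)=\frac{\cG(e_n+\e_j\eta,\e_jN)-H}{\e_j}-H\eta_n .
\end{equation*}
By \eqref{eq:interp}, $Dv_j\to e_n$ and $D^2v_j\to0$ locally uniformly in $R_1$. So on compact subsets, $\phi_j$ solves a uniformly parabolic linear equation with bounded coefficients. By the Krylov--Safonov estimate, a subsequence converges locally uniformly in $R_1$ to a function $\phi$.

The operators $\cF_j$ are uniformly Lipschitz on bounded sets, with a universal constant for large $j$. A subsequence converges to an operator $\cF$ as in Lemma \ref{lem:c1a}; the identity \eqref{eq:structure} follows from \eqref{eq:hom}. The function $\phi$ solves the limit equation. Let $l$ be given by Lemma \ref{lem:c1a}, and set
\begin{equation*}
\zeta_j=e_n+\e_jDl,\qquad\bar\ell_j=\ell_{\zeta_j}+\e_jl(0).
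\end{equation*}
Since $l_t=\cF(Dl,0)$, we have $\bar\ell_j=z+\e_j(l+o(1))$. Hence, for each fixed $h>0$ and large $j$,
\begin{equation}\label{eq:away}
|v_j-\bar\ell_j|\le C_1\e_jr^{1+\alpha}\quad\text{in }R_r\cap\{z\ge h\},
\end{equation}
with $C_1$ universal.

\emph{Step 2: the strip $z<h$.} Fix $|y'|<r/2$ and $-r/2<s\le0$. In the set
\begin{equation*}
E=\{|x'-y'|<r/2,\ -r<z<h,\ s-r/2<t\le s\}
\end{equation*}
consider
\begin{equation*}
\psi^\pm=\bar\ell_j\pm\e_j\Big(C_1r^{1+\alpha}+A\big(|x'-y'|^2+s-t+B(h-z)\big)\Big),\qquad A=C_2/r^2 .
\end{equation*}
In the variables $(x,t)$ we have $\psi^+_t=H(\zeta_j)-\e_jA(1+BH)$. Also, $D\psi^+$ differs from $\zeta_j-\e_jABe_n$ by at most $2\e_jA$, and $\|D^2\psi^+\|\le C\e_jA$. The function $H(\cdot)$ is homogeneous of degree $2+\gamma$. Therefore, in $\{\psi^+>0\}$,
\begin{equation*}
\psi^+_t-\cG(D\psi^+,\psi^+D^2\psi^+)\ge\e_jA\big((1+\gamma)HB-C\big)-O(\e_j^2)>0
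\end{equation*}
if $B$ is a large universal constant and $j$ is large. In the same way, $\psi^-$ is a subsolution in $\{\psi^->0\}$.

We check that $(\psi^-)_+\le v_j\le(\psi^+)_+$ on the parabolic boundary of $E$. On $\{z=h\}$ this is \eqref{eq:away}. On $\{z=-r\}$ we have $v_j=0$ and $\psi^-<0$. On the other faces it follows from $\e_j$-flatness if $C_2$ is large, because $|\bar\ell_j-z|\le C\e_j$. By comparison, the inequalities hold in $E$.

Choose $h$ with $2ABh\le r^{1+\alpha}$ and evaluate at $x'=y'$, $t=s$. This gives the claimed flatness for $|z|\le h$. For $z<-h$ it is trivial, since $v_j=0$ and $\bar\ell_j<0$ there.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:flat}]
Let $P$ be a free boundary point in $B_{3/4}\times(-3/4,0)$. By Lemma \ref{lem:wait}, $P$ is a limit of points of $\{u>0\}$ that are not later than $P$. Iterating Lemma \ref{lem:improve}, we find $\zeta_P$ with $|\zeta_P-\zeta|\le C\bar\e$ such that
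\begin{equation}\label{eq:pointwise}
u\text{ is }C\bar\e r^{1+\alpha}\text{-flat in }P+Q_r\text{ with respect to }\ell_{\zeta_P}(\cdot-P),\qquad r\le1/4 .
\end{equation}
If $P'$ is a nearby free boundary point that is not later than $P$, comparison of the two expansions gives
\begin{equation*}
|\ell_{\zeta_P}(P'-P)|\le C\bar\e|P'-P|^{1+\alpha},\qquad|\zeta_P-\zeta_{P'}|\le C\bar\e|P'-P|^\alpha .
\end{equation*}
Hence, at a fixed time, each line parallel to $\zeta$ meets the free boundary at most once. By flatness it does meet it. Thus the free boundary is a $C^{1,\alpha}$ graph in the direction $\zeta$, with $\{u>0\}$ on one side and with normal $(\zeta_P,H(\zeta_P))$. As $H>0$, it is also a graph $t=T(x)$.

Let $X\in\{u>0\}$ be at a small distance $d$ from the free boundary. Take a free boundary point $P$ at the same time with $|X-P|\le Cd$. By \eqref{eq:pointwise}, the estimate \eqref{eq:interp} applies to $v(X+d\,\cdot)/d$ with $\delta=Cd^\alpha$. It gives
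\begin{equation*}
|Dv-\zeta_P|+|v_t-H(\zeta_P)|+d\|D^2v\|\le Cd^{\alpha\vartheta}\quad\text{in }X+Q_{cd},
\end{equation*}
together with the corresponding scaled H\"older bounds. Therefore $Dv$, $v_t$ and $vD^2v$ are H\"older continuous up to the free boundary. At $P$ they equal $\zeta_P$, $H(\zeta_P)$ and $0$. After renaming $\alpha$, the proof is complete.
\end{proof}

\subsection{Higher regularity}
\begin{proof}[Proof of the second assertion of Theorem \ref{thm:flat}]
Near a regular point, $u$ is flat at small scales, so the conclusions of the previous proof hold. Normalize the point to be the origin, with $Dv=e_n$, and define $h$ by $v(x',h(x',z,t),t)=z$. Then $h$ is smooth for $z>0$. The functions $Dh$, $h_t$ and $zD^2h$ are H\"older continuous up to $\{z=0\}$, where the last one vanishes. In case \ref{B}, equation \eqref{eq:pressure} becomes
\begin{equation*}
h_t=zA^{ij}(Dh)h_{ij}-h_z^{-1-\gamma}H\big((-D_{x'}h,1)\big),
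\end{equation*}
where $A$ is smooth and positive definite, and $A^{nn}=\gamma H(Dv)$.

Let $\partial^\nu$ be a derivative in $(x',t)$ of order $|\nu|\ge1$. Then $w=\partial^\nu h$ solves $\cL w=f_\nu$. The coefficients of $\cL$ are H\"older continuous and independent of $\nu$. On $\{z=0\}$ they satisfy $a^{nn}=\gamma H(Dv)$ and $b^n=(1+\gamma)H(Dv)$, so \eqref{eq:coeff} holds near the origin. The right-hand side $f_\nu$ is a smooth function of the quantities $D\partial^{\nu'}h$ and $zD^2\partial^{\nu'}h$ with $|\nu'|<|\nu|$. By induction on $|\nu|$, it suffices to prove the following claim, since it shows that $h(\cdot,0,\cdot)$ is smooth.

\emph{Claim.} If $w$ is bounded and $f=\cL w$ is H\"older continuous, then $Dw$, $w_t$ and $zD^2w$ are H\"older continuous up to $\{z=0\}$.

Fix a point of $\{z=0\}$ and take it as the origin. Subtract $f(0)t$ from $w$, dilate, and divide by a constant. We may then assume that $|w|\le1$ and
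\begin{equation*}
|a-a(0)|+|b-b(0)|+|f|\le\delta|X|^{\alpha'}\quad\text{in }R_1,
\end{equation*}
where $\alpha'>0$ is smaller than the exponent $\alpha$ of Lemma \ref{lem:c1a}. Fix $r$ small. As $\delta\to0$, such functions $w$ converge along subsequences, locally uniformly in $R_1$, to solutions of the equation with frozen coefficients. Lemma \ref{lem:c1a} applies to that equation. So, given $z_0>0$, for small $\delta$ there is an affine solution $l$ of it with $|w-l|\le Cr^{1+\alpha}$ in $R_r\cap\{z\ge z_0\}$.

Now apply Lemma \ref{lem:mp} to $\pm(w-l)$ in translates of $R_{r/2}$, noting that $|\cL(w-l)|\le C\delta$. If $z_0$ is small in terms of $r$, the same bound follows in all of $R_{r/2}$. Choose $r$ so that this bound is at most $(r/2)^{1+\alpha'}$, and iterate. At each step, subtracting an affine function adds to $f$ only the product of $b-b(0)$ and a bounded vector, so the iteration can continue. We obtain an affine $l$ with $|w-l|\le C|X|^{1+\alpha'}$. The interior Schauder estimates in cylinders of size comparable to $z$ now give the claim.
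\end{proof}

\section{A boundary Harnack inequality at the critical set}\label{sec:harnack}
The next theorem is the key estimate. It assumes nothing about the set $\{Du=0\}$ after the initial time, and it assumes no bound on $u$.

\begin{theorem}[Boundary Harnack inequality]\label{thm:harnack}
There is a universal $\epsilon_0>0$ such that the following holds. Let $u$ be a solution in a neighborhood of $\mathcal C=\overline B_r\times[t_1,t_1+\tau]$ relative to $\{t\le t_1+\tau\}$, with $Du(\cdot,t_1)=0$ in $\overline B_r$. Let $0<\epsilon\le\epsilon_0(r^2/\tau)^\beta$, $\delta>0$ and $Y\in\cY(u)$. If
\begin{equation*}
Y\ge0\quad\text{in }\mathcal C\cap\{0<q\le\epsilon\}\qquad\text{and}\qquad Y\ge\delta q\quad\text{on }\mathcal C\cap\{q=\epsilon\},
\end{equation*}
then
\begin{equation*}
Y\ge\tfrac18\delta q\quad\text{in }\mathcal C\cap\{0<q\le\epsilon\}\cap\{|x|\le r/2\}.
\end{equation*}
\end{theorem}

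\begin{proof}
We may take $r=\tau=\delta=1$ and $t_1=0$. Set
\begin{equation*}
\Psi(x,t,\xi)=g(x,t)|\xi|+A|\xi|^{1+\gamma},\qquad g=\frac12-|x|^2-\frac t8,\qquad A=\frac1{4\epsilon^\gamma},
\end{equation*}
and $\psi=\Psi(x,t,Du)$. In $\mathcal C\cap\{q\le\epsilon\}$ we have $\psi\le\frac34q$. Moreover $\psi\le0$ for $|x|=1$, and $\psi\ge q/8$ for $|x|\le1/2$. It is therefore enough to show that $\psi\le Y$ in $\mathcal C\cap\{0<q\le\epsilon\}$.

Suppose that the supremum of $\psi-Y$ over this set is positive. Since $\psi-Y\le q$, it is attained at a point $P$ with $q(P)>0$. At $P$ we have $t>0$, $q<\epsilon$ and $\psi>0$, and hence $|x|<1$.

Let $u^j$ and $L_j$ be given by Lemma \ref{lem:lin} at $P$, and let $\psi^j=\Psi(x,t,Du^j)$. Subtract $|x-x_P|^4+(t-t_P)^2$ to make the maximum strict. The maximum principle then gives points $P_j\to P$ with $L_j(\psi^j-Y^j)(P_j)\ge o(1)$. Thus
\begin{equation}\label{eq:max}
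L_j\psi^j(P_j)\ge o(1).
\end{equation}
We now drop the index $j$. Since $Lu_{x_k}=0$,
\begin{equation*}
L\psi=\Psi_t-a^{kl}\big(\Psi_{x_kx_l}+2\Psi_{x_k\xi_m}u_{ml}+\Psi_{\xi_m\xi_i}u_{mk}u_{il}\big)-b\cdot D_x\Psi .
\end{equation*}
At $\xi=Du$, the eigenvalues of $D_\xi^2\Psi$ are
\begin{equation*}
\gamma(1+\gamma)Aq^{\gamma-1}\qquad\text{and}\qquad\frac{g+(1+\gamma)Aq^\gamma}{q}.
\end{equation*}
Near $P$ we have $g+Aq^\gamma>0$, because $\psi>0$. So both eigenvalues are at least $\gamma Aq^{\gamma-1}$, even where $g$ is negative. The bounds on $a$ and $b$, and Young's inequality, give
\begin{align*}
L\psi&\le-\frac q8+Cq^{1+\gamma}+Cq^\gamma\|D^2u\|-\frac{\lambda\gamma}2Aq^{2\gamma-1}\|D^2u\|^2+o(1)\\
&\le q\Big(-\frac18+Cq^\gamma+\frac CA\Big)+o(1)\le q\Big(-\frac18+C\epsilon^\gamma\Big)+o(1).
\end{align*}
If $\epsilon_0$ is small, this contradicts \eqref{eq:max}.
\end{proof}

For an admissible solution in $B\times(a,b)$, set
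\begin{equation*}
Z=(t-a)u_t+\beta u\in\cY(u).
\end{equation*}
Then $Z\ge0$ in $\{q>0\}$.

\begin{lemma}\label{lem:slope}
Let $u$ be admissible in $B\times(a,b)$, let $B'\Subset B$ be a ball, and let $b'<b$. Then there is a constant $K$, depending on $u$, such that
\begin{equation}\label{eq:slope}
q\le KZ\quad\text{in }\{q>0\}\cap\big(B'\times(a,b']\big).
\end{equation}
Whenever \eqref{eq:slope} holds, $\min\{T,b'\}$ is Lipschitz in $B'$ with constant $K(b'-a)$.
\end{lemma}

\begin{proof}
We first show that $Z>0$ in $\{q>0\}$. Suppose that $Z(x_1,t_1)=0<q(x_1,t_1)$. Let $(t_2,t_1]$ be the maximal interval on which $q(x_1,\cdot)>0$. Since $u$ vanishes for $t$ near $a$, we have $t_2>a$ and $q(x_1,t_2)=0$. By Lemma \ref{lem:lin}, $Z$ vanishes near the segment $\{x_1\}\times(t_2,t_1)$. Hence $(t-a)^\beta Du(x_1,t)$ is constant on it, which is a contradiction.

Cover $\overline{B'}$ by finitely many balls $B_{r/2}(y)$ with $\overline B_r(y)\subset B$. Consider the cylinder over $\overline B_r(y)$ that starts when $u$ still vanishes and ends at time $b'$. Fix $\epsilon$ as in Theorem \ref{thm:harnack}. By continuity, $Z/q$ has a positive lower bound on the compact subset $\{q\ge\epsilon\}$ of this cylinder. Theorem \ref{thm:harnack} then gives \eqref{eq:slope}.

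Let $\hat u=(t-a)^\beta u$ and $K'=K(b'-a)$. By \eqref{eq:slope}, $|D\hat u|\le K'\hat u_t$ wherever $D\hat u\ne0$. For a unit vector $e$, consider $s\mapsto\hat u(x+se,t+K's)$. Its lower right Dini derivative is nonnegative where $D\hat u\neq0$. It is also nonnegative where $D\hat u=0$, because $\hat u$ is nondecreasing in $t$ and $D\hat u$ is continuous. So this function is nondecreasing. Thus $u(x,t)>0$ implies $u(y,t+K'|x-y|)>0$ for $x,y\in B'$, as long as the second time is at most $b'$. This is the Lipschitz bound.
\end{proof}

\section{Classification of free boundary points}\label{sec:class}
We prove Theorem \ref{thm:class} for every admissible solution in $B\times(a,b)$, at every point $x_0\in B$ with $T(x_0)<b$. This generality is needed in Section \ref{sec:size}. We first record that flatness is stable.

\begin{lemma}\label{lem:stable}
Let $u_j\ge0$ be solutions in $B_1\times[t_1,t_2]$ with $u_j(\cdot,t_1)=0$. Suppose that $u_j\to w$ locally uniformly, where $w$ is nondecreasing in $t$.
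\begin{enumerate}[label=\textup{(\roman*)}]
\item If $w(\cdot,s)=0$ in $B_{2\rho}(y)\subset B_1$, then $u_j=0$ in $B_{\rho/2}(y)\times[t_1,s]$ for large $j$.
\item If $w$ is $\e$-flat in a backward cylinder, then for large $j$ the function $u_j$ is $3\e$-flat in any given smaller backward cylinder with the same top center.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) follows from Lemma \ref{lem:wait}. For (ii), let $\ell$ be the affine function. The lower bound follows from the uniform convergence of the pressures, and so does the upper bound in $\{\ell\ge-2\e\}$. In $\{\ell\le-2\e\}$ we have $u_j=0$ for large $j$, by (i) and a covering argument.
\end{proof}

\subsection{The set of limiting slopes}
Translate the point to the origin, so that $T(0)=0$ and $a<0$. Define
\begin{equation*}
u_r(x,t)=r^{-1-\beta}u(rx,rt),\qquad m(r)=\sup_{B_1}u_r(\cdot,0).
\end{equation*}
The pressure of $u_r$ is $v_r$, and $u_r$ is admissible with $a/r$ in place of $a$. Define the \emph{slope}
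\begin{equation*}
\sigma=\frac{Du}{\widetilde Z}\quad\text{in }\{q>0\},\qquad\text{where}\quad\widetilde Z=\frac Z{|a|}=\Big(1+\frac t{|a|}\Big)u_t+\frac\beta{|a|}u .
\end{equation*}
The slope of $u_r$ at $X$ equals the slope of $u$ at $rX$. Let $S(r)$ be the closure of the set of values of $\sigma$ in $\{q>0\}\cap(B_r\times(a,0])$.

For small $r$, the set $S(r)$ is compact by Lemma \ref{lem:slope}. It is nonempty: by Lemma \ref{lem:wait}, $u(\cdot,0)$ does not vanish identically in $B_r$, whereas $u(0,0)=0$. The sets $S(r)$ are nested, so
\begin{equation*}
S=\bigcap_{r>0}S(r)
\end{equation*}
is compact and nonempty. By Lemma \ref{lem:slope},
\begin{equation}\label{eq:Kr}
T(x)\ge-K(r)|x|\quad\text{in }B_r,\qquad\text{where }K(r)=\max_{\sigma\in S(r)}|\sigma| .
\end{equation}
Let $K$ be a Lipschitz constant of $T$ near the origin.

Suppose that $r_j\to0$ and that $m(r_j)$ is bounded. By monotonicity, the functions $u_j=u_{r_j}$ are uniformly bounded in $B_1$ for $t\le0$. We call any subsequential limit $w$ in $B_1\times(-\infty,0]$ a \emph{bounded blow-up}. It is a solution, it is nondecreasing in $t$, and it vanishes for $t\le-K|x|$. The functions $\widetilde Z_j$ associated with $u_j$ converge to $w_t$ in $\{Dw\neq0\}$. Therefore
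\begin{equation}\label{eq:slopew}
w_t>0\quad\text{and}\quad Dw/w_t\in S\qquad\text{in }\{Dw\ne0\}.
\end{equation}

The slope of $W_\zeta$ is $\zeta/H(\zeta)$. The map $\zeta\mapsto\zeta/H(\zeta)$ is a bijection of $\R^n\setminus\{0\}$ that preserves directions. A point $\xi\in S$ is \emph{exposed} if it is the only maximizer of $\sigma\mapsto e\cdot\sigma$ on $S$, for some unit vector $e$.

\begin{lemma}\label{lem:wave}
Let $\xi=\zeta/H(\zeta)\neq0$ be an exposed point of $S$. Then every bounded blow-up $w$ satisfies
\begin{equation*}
w=W_\zeta\quad\text{in }\{x\in B_1:\zeta\cdot x\ge0\}\times(-\infty,0].
\end{equation*}
\end{lemma}

\begin{proof}
Let $e$ expose $\xi$, and fix a small $\rho>0$. In this proof, $O(\rho)$ may depend on $\xi$ and $K$.

\emph{Step 1: the slope $\xi$ is attained.} Let $h_j=\max_{S(r_j)}e\cdot\sigma$, so that $h_j\to e\cdot\xi$. The function
\begin{equation*}
Y_j=h_j\widetilde Z_j-e\cdot Du_j\in\cY(u_j)
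\end{equation*}
is nonnegative for $x\in B_1$, $t\le0$. Put $\mathcal C=\overline B_\rho\times[-K\rho,0]$ and $\epsilon=\epsilon_0(\rho/K)^\beta$. The function $u_j$ and its gradient vanish at the bottom of $\mathcal C$.

Suppose that $Y_j\ge\delta|Du_j|$ on $\mathcal C\cap\{|Du_j|=\epsilon\}$ for some $\delta>0$. Since $u_j\ge0$ vanishes on the axis $\{x=0,\ t\le0\}$, so does $Du_j$. Hence $|Du_j|\le\epsilon$ in $B_{\rho'}\times\{t\le0\}$ for some $\rho'\in(0,\rho/2)$. By Theorem \ref{thm:harnack}, $Y_j\ge\delta|Du_j|/8$ at the noncritical points of this set. Dividing by $\widetilde Z_j$, we get
\begin{equation*}
h_j-e\cdot\sigma\ge\delta|\sigma|/8\quad\text{for all }\sigma\in S(\rho'r_j).
\end{equation*}
We may take $\sigma=\xi$, which gives $\delta\le8(h_j-e\cdot\xi)/|\xi|$. The right-hand side tends to zero.

It follows that there are points $P_j\in\mathcal C$ with $|Du_j(P_j)|=\epsilon$ and $Y_j(P_j)\to0$. A limit point $P=(x_P,t_P)\in\mathcal C$ satisfies
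\begin{equation*}
|Dw(P)|=\epsilon\quad\text{and}\quad Y(P)=0,\qquad\text{where }Y=(e\cdot\xi)w_t-e\cdot Dw .
\end{equation*}
By \eqref{eq:slopew} and the choice of $e$, we have $Y\ge0$ in $\{Dw\neq0\}$, with equality exactly where $Dw=\xi w_t$.

\emph{Step 2: $w$ is a wave before time $t_P$.} Let $U\subset\{Dw\ne0\}\cap\{t\le t_P\}$ be convex, open relative to $\{t\le t_P\}$, and contain $P$. By Lemma \ref{lem:lin}, $Dw=\xi w_t$ in $U$. Hence $w=f(\ell_\zeta)$ in $U$, with $f'>0$. The equation forces $f''>0$ and then reads $((f')^\gamma)'=1$. So there are constants $k$ and $c$, determined by $w$ near $P$, such that
\begin{equation}\label{eq:wave}
w=k+\frac{(\ell_\zeta+c)^{1+\beta}}{1+\beta}\quad\text{in }U .
\end{equation}
Since $|Dw(P)|=\epsilon$, we have $0<\ell_\zeta(P)+c=O(\rho)$, and hence $c=O(\rho)$.

Formula \eqref{eq:wave} holds in the whole convex set
\begin{equation*}
E=\{x\in B_1,\ t\le t_P,\ \ell_\zeta+c>0\}.
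\end{equation*}
Indeed, follow a segment in $E$ that starts at $P$. As long as $Dw\neq0$ on it, we may take a thin tube around it for $U$. The gradient of the right-hand side of \eqref{eq:wave} does not vanish in $E$, so $Dw$ cannot have a first zero on the segment.

\emph{Step 3: $k=0$.} Let $\Pi=\{x\in B_1:\ell_\zeta(x,t_P)+c>0\}$. The plane $\{\ell_\zeta+c=0\}$ passes a point $x\in\Pi$ at a time $t(x)<t_P$. At that time $w=k$ and $Dw=0$ at $x$. By monotonicity, $0\le w(x,t)\le k$ for $t\le t(x)$.

Choose $t'=O(\rho)$ with $t'<\min\{t(x_P),-K\rho\}$. Then $w(x_P,t')=0$. Also $w(\cdot,t')\le k$ in the slab $\{x\in\Pi:t(x)\ge t'\}$, with equality and zero gradient on the face $\{t(x)=t'\}$. This face is at distance $O(\rho)$ from $x_P$, in the direction $\zeta$.

Suppose that $k>0$. Move a small ball centered at $x_P$ in the direction $\zeta$, until it first touches $\{w(\cdot,t')\ge k\}$ at a point $y$. The point $y$ lies on the face or is an interior maximum point. In both cases $Dw(y,t')=0$. On the other hand, $\cM^+(D^2w)\ge0$ wherever $Dw\ne0$, because $w_t\ge0$. Hopf's barrier has nonvanishing gradient, so the usual proof of Hopf's lemma applies and gives $Dw(y,t')\neq0$. This contradiction shows that $k=0$.

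We conclude that the pressure of $w$ equals $(\ell_\zeta+c)_+$ in $\Pi\times(-\infty,t_P]$. Since $c$ and $t_P$ are $O(\rho)$, the lemma follows by letting $\rho\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}
Suppose first that $m(r)\to\infty$. This is case (iii). Given $\delta>0$, Lemma \ref{lem:expand} with $\tau=\delta r$ shows that $T\le\delta r$ in $B_r$ for small $r$. Thus \eqref{eq:criterion} fails.

From now on assume that $\liminf_{r\to0}m(r)<\infty$, so that bounded blow-ups exist. We claim that $S\ne\{0\}$. By \eqref{eq:Kr}, $u$ vanishes in $B_r$ at time $-K(r)r$, whereas $u(0,t)>0$ for all $t>0$. Lemma \ref{lem:wait} and monotonicity then give $m(r)\ge cK(r)^{-\beta}$. So $K(r)$ does not tend to zero, which proves the claim.

Let $\xi_1=\zeta_1/H(\zeta_1)$ be a point of $S$ farthest from the origin. It is nonzero and exposed. There are two cases.

\smallskip
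\noindent(\textbf{Case 1}: $\sigma\cdot\xi_1\ge0$ for all $\sigma\in S$.) Let $w$ be a bounded blow-up. By \eqref{eq:slopew}, $w$ is nondecreasing in the direction $\zeta_1$. By Lemma \ref{lem:wave}, it equals $W_{\zeta_1}$ for $\zeta_1\cdot x\ge0$. In particular it vanishes on $\{\zeta_1\cdot x=0\}$ for $t\le0$, and hence also for $\zeta_1\cdot x<0$. Thus $w=W_{\zeta_1}$.

Each $u_j$ is continuous up to some positive time. So we can choose $\delta_j\downarrow0$ such that $u_j(x,t+\delta_j)$ still converges to $W_{\zeta_1}$. Normalize $|\zeta_1|=1$ by \eqref{eq:scaling}. Lemma \ref{lem:stable} and Theorem \ref{thm:flat} show that, for large $j$, the point $(0,-\delta_j)$ is regular for this translate. Hence the origin is regular for $u$. This is case (i), and \eqref{eq:criterion} holds because $DT(0)\neq0$.

\smallskip
\noindent(\textbf{Case 2}: $\sigma\cdot\xi_1<0$ for some $\sigma\in S$.) Let $\xi_2=\zeta_2/H(\zeta_2)$ be a point of $S$ farthest from $L\xi_1$. It is exposed, and $\xi_2\cdot\xi_1<0$ if $L$ is large. By Lemma \ref{lem:wave}, every bounded blow-up equals $W_{\zeta_i}$ for $\zeta_i\cdot x\ge0$, $i=1,2$. The two waves have different slopes, so the open half-spaces $\{\zeta_i\cdot x>0\}$ cannot intersect. Therefore $\zeta_2=-\theta\zeta_1$ with $\theta>0$, and every bounded blow-up is the same function
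\begin{equation*}
w=W_{\zeta_1}+W_{\zeta_2}.
\end{equation*}

It remains to show that $m$ is bounded. Let $m_0=\sup_{B_1}w(\cdot,0)$ and $M=2m_0+1+\liminf_{r\to0}m(r)$. By compactness and the homogeneity of $w$, there is $r_0>0$ such that
\begin{equation*}
r\le r_0\ \text{ and }\ m(r)\le M\qquad\Longrightarrow\qquad m(r/2)\le2m_0\le M .
\end{equation*}
By induction, $m$ is bounded along a dyadic sequence. Since $m(sr)\le s^{-1-\beta}m(r)$ for $s\le1$, it is bounded near $0$. Hence $u_r\to w$ in $B_1\times(-\infty,0]$ as $r\to0$, and by scaling the convergence holds locally uniformly in $\R^n\times(-\infty,0]$. This is case (ii).

Finally, $w(\cdot,0)>0$ outside a hyperplane. So for every $\delta>0$ and small $r$, each point of $B_r$ is within $\delta r$ of a point where $T<0$. The Lipschitz bound gives $T\le K\delta r$ in $B_r$, and \eqref{eq:criterion} fails.

\smallskip
The three alternatives clearly exclude one another. \qed

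\section{The size of the singular set}\label{sec:size}
In this section $u$ solves \eqref{eq:main}--\eqref{eq:data}. For $\overline B_r(x_0)\subset\Omega_0$ put
\begin{equation*}
\omega(r)=T(x_0)-\min_{\overline B_r(x_0)}T,\qquad\theta_0=4^{-2-\gamma}.
\end{equation*}
Since $u$ is bounded, Lemma \ref{lem:wait} gives
\begin{equation}\label{eq:omega}
\omega(r)\ge c_1r^{2+\gamma},
\end{equation}
where $c_1>0$ depends also on $\|u_0\|_{L^\infty}$.

\begin{lemma}\label{lem:hole}
There is a universal $\eta\in(0,1/2)$ such that the following holds. If $\omega(r)\le\eta T(x_0)$ and $\omega(r/2)\ge\theta_0\,\omega(r)$, then $B_r(x_0)$ contains a ball of radius $\eta r$ over which all points of $\Gamma$ are regular.
\end{lemma}

\begin{proof}
Suppose that the lemma fails for $\eta=1/j$, $j\ge3$. Rescale the counterexamples by \eqref{eq:scaling}, with $t_0=T(x_0)$ and $\tau=\omega(r)$. We obtain solutions $u_j$ in $\R^n\times(a_j,\infty)$, with $a_j\le-j$, such that $(t-a_j)^\beta u_j$ is nondecreasing. Their arrival times satisfy
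\begin{equation*}
T_j(0)=0,\qquad T_j\ge-1\ \text{ in }B_1,\qquad T_j(y_j)\le-\theta_0\ \text{ for some }y_j\in\overline B_{1/2}.
\end{equation*}
Since $u_j(0,0)=0$, Lemma \ref{lem:expand} gives $u_j\le C_0|t|^{-\beta}$ in $B_1\times[-2,0)$ for large $j$. A subsequence converges locally uniformly to a solution $w$ that is nondecreasing in $t$ and admissible in $B_1\times(-2,0)$. Let $T_w$ be its arrival time.

We have $T_w(0)=0$. By Lemma \ref{lem:stable}(i), $w(\cdot,-\theta_0/2)$ does not vanish identically near a limit point of $y_j$. Hence $\min\{T_w,-\theta_0/4\}$ is not constant. It is locally Lipschitz by Lemma \ref{lem:slope}. So there is a point $y\in B_1$ at which it is differentiable with nonzero gradient, and necessarily $s=T_w(y)<-\theta_0/4$. By \eqref{eq:criterion}, the point $(y,s)$ is regular for $w$.

Therefore, after a fixed scaling, $w$ is $\bar\e/6$-flat in a small backward cylinder whose top center lies slightly above $(y,s)$. By Lemma \ref{lem:stable}(ii) and Theorem \ref{thm:flat}, for large $j$ all free boundary points of $u_j$ in a fixed neighborhood of $(y,s)$ are regular. Moreover $T_j\to T_w$ uniformly near $y$, by uniform convergence and Lemma \ref{lem:stable}(i). Hence the free boundary of $u_j$ is regular over a fixed ball centered at $y$. For large $j$ this is a contradiction.
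\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partial}]
The regular set is open by definition. Let $E$ be the set of points $x$, in a fixed compact subset of $\Omega_0$, with $(x,T(x))\in\Sigma$. In this proof, $C'$ denotes constants that may depend on $u$ and on the compact set.

Choose $j_0\ge0$ such that $\overline B_r(x_0)\subset\Omega_0$ and $\omega(r)\le\eta T(x_0)$ for all $x_0\in E$ and $r\le2^{-j_0}$. Fix $x_0\in E$ and $J>j_0$. Let $N$ be the number of indices $j\in[j_0,J]$ with $\omega(2^{-j-1})<\theta_0\,\omega(2^{-j})$. By \eqref{eq:omega},
\begin{equation*}
c_12^{-(J+1)(2+\gamma)}\le\theta_0^N\omega(2^{-j_0}),
\end{equation*}
so $N\le J/2+C'$. By Lemma \ref{lem:hole}, for at least $J/2-C'$ indices $j\le J$ there is a ball
\begin{equation*}
B_{\eta2^{-j}}(y_j)\subset B_{2^{-j}}(x_0)\setminus E .
\end{equation*}

We conclude by the mean porosity argument of \cite{KR97}, which we recall. Let $d=\dist(\cdot,E)$, let $B$ be a ball containing $\{d\le1\}$, and define
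\begin{equation*}
f(x)=\int_{B\setminus E}\mathbf 1_{\{|x-y|\le4d(y)/\eta\}}\,d(y)^{-n}\,dy .
\end{equation*}
Let $g\ge0$, let $Mg$ be its maximal function, and let $s\ge2$ have conjugate exponent $s'$. Then
\begin{equation*}
\int fg\le C\int_BMg\le Cs|B|^{1/s}\|g\|_{L^{s'}} .
\end{equation*}
Thus $\|f\|_{L^s}\le Cs|B|^{1/s}$ for all $s\ge2$. It follows that $|\{f>k\}|\le C|B|e^{-ck}$ for $k\ge C$.

Now let $|x-x_0|\le2^{-J}$. On each ball $B_{\eta2^{-j-1}}(y_j)$ we have $\eta2^{-j-1}\le d\le2^{-j}$, and hence $|x-y|\le4d(y)/\eta$. Each of these balls therefore contributes at least $c\eta^n$ to $f(x)$. Their overlap is at most $C\log(1/\eta)$. Hence $f(x)\ge cJ-C'$, and we obtain
\begin{equation*}
|\{d\le2^{-J}\}|\le C'2^{-\e J}
\end{equation*}
for a universal $\e\in(0,1)$. Thus $\dim_{\mathcal H}E\le n-\e$.

Since $T$ is locally Lipschitz in $\Omega_0$, the same bound holds for $\Sigma$. The bound for almost every time slice follows from Eilenberg's inequality \cite[2.10.25]{Fed69}, applied to $T$ on $E$.
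\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eventual}]
We verify \eqref{eq:criterion} by a reflection and scaling argument that goes back to \cite{CVW87}. Let $t_2=T(x_0)>\sup_{\overline B_R}T$, so that $|x_0|>R$. Fix $t_1$ between these two times.

Compare $u$ with its reflection in a hyperplane that does not meet $B_R$. This gives
\begin{equation}\label{eq:radial}
u(sx,t)\le u(x,t)\quad\text{for }|x|\ge R\text{ and }s\ge1 .
\end{equation}
Let $M=\|u_0\|_{L^\infty}$. The B\'enilan--Crandall argument also applies to $M-u$, and shows that $t^\beta(M-u)$ is nondecreasing. Hence
\begin{equation}\label{eq:time}
u(x,t')\le u(x,t)+M\beta\log(t'/t)\quad\text{for }t'\ge t>0.
\end{equation}

Let $m>0$ be the minimum of $u$ on $\partial B_R\times[t_1,t_2]$. For $b\in(0,1)$, $k=\beta(2+\gamma-b)$ and $s\ge1$, the function
\begin{equation*}
u^s(x,t)=s^{-k}u\big(sx,\,t_1+s^b(t-t_1)\big)
\end{equation*}
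is a solution, by \eqref{eq:scaling}. By \eqref{eq:radial}, $u^s\le u$ for $t=t_1$ and $|x|\ge R$. On $\partial B_R\times[t_1,t_2]$, the inequalities \eqref{eq:radial} and \eqref{eq:time} give
\begin{equation*}
u^s\le s^{-k}(u+M\beta b\log s)\le u,
\end{equation*}
provided that $b$ is so small that $M\beta b\le km$. By comparison, $u^s(x_0,t_2)\le u(x_0,t_2)=0$. Therefore
\begin{equation*}
T(sx_0)-T(x_0)\ge(s^b-1)(t_2-t_1)\quad\text{for all }s\ge1 .
\end{equation*}
This implies \eqref{eq:criterion}. The conclusion follows from Theorems \ref{thm:class} and \ref{thm:flat}.
\end{proof}

\end{document}
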